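\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\vep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Vt}{V^{\mathrm{t}}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title[Transient cocycles and periodic billiards]
{Transient cocycles over interval exchange transformations and periodic billiards}
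\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the periodic wind-tree model whose obstacle is a parallelogram
with angles $\pi/3$ and $2\pi/3$ is transient. For almost all side lengths and
lattices, almost every trajectory tends to infinity, although the mean
displacement vanishes in every direction. This follows from a criterion, in
terms of Lyapunov exponents, for the transience of $\Z^2$-covers of an
individual translation surface.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $T:I\to I$ be an ergodic interval exchange transformation (IET) and let
$\varphi:I\to\Z^\ell$ be constant on the exchanged intervals. The sums
\[\varphi^{(n)}=\varphi+\varphi\circ T+\dots+\varphi\circ T^{n-1}\]
form a stationary walk in $\Z^\ell$. Either this walk returns to $0$ infinitely
often almost surely, and the cocycle is \emph{recurrent}, or it tends to
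infinity almost surely, and the cocycle is \emph{transient}. Recurrence requires
zero mean. For $\ell=1$ nothing more is needed, so the first real problem
arises for $\ell=2$.

\vskip 3mm The main source of such cocycles is the billiard in the plane with
$\Z^2$-periodic rational polygonal obstacles. Conze and Fr\k{a}czek \cite{CF}
pointed to the recurrence and ergodicity of these billiards as open questions.
They proved recurrence for zero mean cocycles over IETs of periodic type when
the two largest Lyapunov exponents satisfy $\theta_2/\theta_1<1/\ell$. For
later work on skew products over IETs see, for example, \cite{CR,ABT,ACRT}.

\vskip 3mm For billiards, the known results have pointed towards recurrence.
The periodic Lorentz gas with dispersing obstacles and finite horizon is
recurrent \cite{Co,Sch}. The wind-tree model with rectangular obstacles is
superdiffusive \cite{DHL} and not ergodic \cite{FU}. It is nevertheless
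recurrent in almost every direction, by Hubert, Leli\`evre and Troubetzkoy
\cite{HLT} for some rectangles and by Avila and Hubert \cite{AH} for all of
them; see \cite{FH} for other lattices. Its divergent directions \cite{De} form
a null set. Parallel barriers give transience for a trivial reason, since the
particle drifts along them. To our knowledge, no periodic polygonal billiard
without drift was known to be transient in almost every direction. We show that
it is enough to replace the rectangle by a parallelogram.

\vskip 3mm Let $\mathcal P$ be the open set of
$p=(a,b,L_1,L_2)\in\R_+^2\times\C^2$ such that $\Z L_1+\Z L_2$ is a lattice and
the translates by this lattice of the closed parallelogram with sides $a$ and
$be^{i\pi/3}$ are pairwise disjoint. Consider the billiard in their complement.

\begin{theorem}\label{billiard}
For almost every $p\in\mathcal P$, almost every direction and almost every
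starting point, the billiard trajectory tends to infinity.
\end{theorem}

The unfoldings of these tables form a null set in their moduli space, so a
statement about typical translation surfaces would not apply. We prove a
criterion for an individual surface. Let $\cM$ be a component of a stratum of
translation surfaces of genus $g\ge3$, or a hyperelliptic locus of genus
$g\geq 3$. Let $1=\theta_1>\theta_2>\dots>\theta_g$ be its positive Lyapunov
exponents. Call $(X,\omega)$ \emph{Diophantine} if the group
$\{u\in H_1(X,\Z):\int_u\omega=0\}$ has rank less than $2g-2$, and
$|\int_u\omega|\ge C^{-1}|u|^{-C}$ for some $C$ and all $u$ outside this group.

\begin{theorem}\label{main}
Let $X\in\cM$ be Diophantine, with dense $\SL(2,\R)$-orbit. Let
$f_1,f_2\in H^1(X,\Z)$ be linearly independent and without drift, that is,
$\int_Xf_i\wedge\omega=0$. If $\theta_2+\theta_3>1$, then in almost every
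direction almost every trajectory on the $\Z^2$-cover defined by $(f_1,f_2)$
tends to infinity.
\end{theorem}

In other words, the corresponding cocycles over the Poincar\'e maps are
transient. The threshold is sharp, since they are recurrent when
$\theta_2+\theta_3<1$ (Remark~\ref{sharp}). The idea that a sum of exponents
should decide recurrence is not new; we associate it with Delecroix and Zorich,
cf.\ \cite{AH}. It cannot be the whole story, because the two exponents of the
rectangular model are both $2/3$.

\vskip 3mm The proof views a trajectory as a self-affine curve in the plane and
uses the entropy method of Hochman \cite{Ho}, with local entropy averages
\cite{HS}. Treating the coordinate projections before the planar measure
follows Rapaport's work on diagonal self-affine measures \cite{Ra}. Two further
ingredients are needed. The first is an exponential separation property along a
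single Teichm\"uller disc, whose proof borrows the induction on sublattices
from \cite{KM}. The second is the passage from entropy to transience. If
returns at a large scale were not exponentially rare, the choice of the
direction would act on the small scales as a noise of positive entropy. The
endpoint of the trajectory would then have more entropy than a curve of its
length can carry.

\vskip 3mm Section~\ref{prelim} collects the results that we quote and fixes
the notation. Separation is proved in Section~\ref{sepsec}, the entropy
estimates in Section~\ref{entsec} and Theorem~\ref{main} in
Section~\ref{transsec}. Section~\ref{billsec} deals with the billiard. Two
technical proofs are placed in the appendices.

\section{Preliminaries}\label{prelim}

Logarithms are to base $2$, and we put
\[g_t=\begin{pmatrix}2^t&0\\0&2^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.\]
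Unless stated otherwise, renormalization times $t$ are non-negative integers.

\subsection{The Kontsevich--Zorich cocycle}\label{kz}

Let $\mu$ be the affine probability measure on $\cM$. We pass to a finite cover
to avoid orbifold points. Let $V=H^1(X,\R)$, with its lattice $V_\Z$ and
intersection form $\langle\cdot,\cdot\rangle$. We identify $V$ with homology,
and transport it along $\SL(2,\R)$-orbits by the flat connection. We have the
invariant splitting $V=\Vt\oplus V^0$, where $\Vt$ is spanned by $\Re\omega$
and $\Im\omega$, and $V^0$ is its symplectic complement. The Hodge norms satisfy
$|v|_{AY}\le\|A\|\,|v|_Y$ for $A\in\SL(2,\R)$ \cite{Fo}. We use the following
theorems.

\begin{itemize}
\item[(A)] The Lyapunov spectrum of $V$ is simple \cite{AV,BDGGS}.
\item[(B)] Suppose that the orbit of $X$ is dense in $\cM$. Then the
trajectory $g_tu_sX$, $t\in\R_+$, equidistributes to $\mu$ for almost every $s$
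\cite{CE}. Its averages over $t\in[0,m]$ and over $s$ in a fixed interval also
converge to $\mu$ \cite{EMM}.
\item[(C)] The algebraic hull of the cocycle on $V$ is
$\SL(\Vt)\times\operatorname{Sp}(V^0)$ \cite{EFW}.
\item[(D)] Suppose that an $\SL(2,\R)$-cocycle over $\mu$ is log-integrable and
has no proper non-zero measurable invariant subbundle. Then every measure on
its projective bundle which projects to $\mu$ and is invariant under all $g_t$
and $u_s$ is carried by the top Oseledets space \cite{BEW}.
\end{itemize}

In \cite{CE} rotations are used in place of $u_s$, which is equivalent. Since
each $g_m$ is ergodic, the equidistribution in (B) also holds along every
arithmetic progression of times. In particular the gaps between visits to a
compact set are $o(t)$, and so the length $\lambda_t$ of the shortest non-zero
vector of $V_\Z$ at time $t$ satisfies $\lambda_t\ge2^{-o(t)}$.

By (C), each $\Lambda^rV$ splits into \emph{summands} corresponding to
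irreducible representations of the hull, and (D) applies to each of them. A
non-trivial summand $\cW$ has top exponent $\Theta(\cW)\ge\theta_2$. This
exponent is $\theta_2$ for $V^0$, and $\theta_2+\theta_3$ for the primitive
part of $\Lambda^2V^0$.

For $J=\{2\}$, $\{3\}$ or $\{2,3\}$, let $E_J(Y)\subset V^0$ be the sum of the
Oseledets lines with exponents $\theta_j$, $j\in J$. Let
$\Theta_J=\sum_{j\in J}\theta_j$, and let $\mu_J$ be the law of $(Y,E_J(Y))$ in
the Grassmannian bundle. A pair $(Y,G)$ with $G\subset V^0$ is \emph{generic of
type $J$} if $(g_tY,G)$ equidistributes to $\mu_J$. Again this holds along all
arithmetic progressions. By (A), every $g_m$-invariant measure on a
Grassmannian bundle of $V^0$ which projects to $\mu$ is carried by sums of
Oseledets lines.

\subsection{Paths and their scales}

Fix a pair $(Y,G)$ with $\dim G\le2$, and write $|\cdot|_t$ for the Hodge norm
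on $g_tY$. Let $\widehat Y$ be the maximal abelian cover of $Y$ and
$(\phi_\tau)$ its vertical flow. Integrating harmonic representatives gives a
map $U:\widehat Y\to G^*$ with
\[U(z+v)=U(z)+\bar v\quad(v\in V_\Z),\qquad\text{where }
\bar v=\langle\cdot,v\rangle|_G.\]
A \emph{path} of $(Y,G)$ is a map $S(\tau)=U(\phi_\tau z)-U(z)$, where the orbit
of $z$ avoids the singularities. Define norms on $G$ by
\[N_t(h)=\max\Big(\sup_{S,\ 0\le\tau\le2^t}|S(\tau)(h)|,\
\max_{t'\le t}|h|_{t'}\Big).\]
Let $\|\cdot\|_t$ be the dual norm on $G^*$ and $B_t$ its unit ball. Then
$B_t\subset B_{t+1}\subset2B_t$, and in time at most $2^t$ a path moves by an
element of $B_t$.

Let $U^t$ be the analogue of $U$ for the harmonic representatives on $g_tY$.
The difference $U^t-U$ descends to $Y$. We call $t$ \emph{$K$-regular} if
$g_tY$ has no saddle connection shorter than $1/K$ and, for all $h\in G$,
\[N_t(h)\le K|h|_t,\qquad\osc\,(U^t-U)(h)\le K|h|_t.\]
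In that case $B_t$ agrees with the dual Hodge ball of $g_tY$ up to the factor
$K$. Moreover, every piece $\tau\mapsto S(\tau_0+2^t\tau)-S(\tau_0)$ of a path
stays within $KB_t$ of a path of $(g_tY,G)$.

\begin{lemma}\label{regular}
For every $\vep>0$ there is $K$ such that, for every generic pair, the times
which are not $K$-regular have upper density at most $\vep$.
\end{lemma}

The proof is given in Appendix~\ref{appB}.

\begin{lemma}\label{continuity}
Suppose that $Y_0$ has no vertical saddle connection, and let $m\ge1$. For all
$(Y,G)$ close enough to $(Y_0,G_0)$, every path of $(Y,G)$ stays on $[0,2^m]$
within distance $1$ of a path of $(Y_0,G_0)$. Here $G$ is identified with $G_0$
by a linear map close to the identity, and distances are taken in the dual
Hodge norm.
\end{lemma}

\begin{proof}
Let $Y_n\to Y_0$. A limit of regular vertical segments of length $2^m$ on $Y_n$
meets at most one singularity of $Y_0$, and turns there by the angle $\pi$. So
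it is a limit of regular vertical segments of $Y_0$. Harmonic forms vary
continuously, and the claim follows by compactness.
\end{proof}

\begin{lemma}\label{labels}
Let $j$ be $K$-regular. One can attach to each $z\in\widehat Y$ a \emph{label}
$(v,a)$, with $v\in V_\Z$ and $a$ in a set of size $O(1)$, and a \emph{height}
$y\in[0,2^j)$, with the following properties.
\begin{itemize}
\item[(i)] $U(z)=\bar v+\Psi_a(y)+O(1)$, where each $\Psi_a$ is a translate of
a path.
\item[(ii)] The vertical coordinate of $z$ is $y$ plus a function of the label.
\item[(iii)] A straight segment of length $n\ge1$ in the metric of $g_jY$ meets
$O(n)$ labels. If its ends have labels $(v,a)$ and $(v',a')$, then
$|v'-v|_j=O(n)$, and the holonomy of $v'-v$ on $g_jY$ is within $O(1)$ of that
of the segment.
\end{itemize}
The constants depend only on $K$ and on a compact set containing $Y$.
\end{lemma}

\begin{proof}
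Cover $g_jY$ by $O(1)$ embedded rectangles $R_a$ with horizontal and vertical
sides of length less than $1$. Lift them to a subset of the cover of bounded
diameter. Assign each $z$ to a translate $R_a+v$ containing it, and let $y$ be
its height in this rectangle, measured on $Y$. Let $\Psi_a$ be the restriction
of $U$ to a regular vertical line crossing $R_a$. The rectangles have width at
most $2^{-j}$ on $Y$, which gives (i). Property (ii) is clear, and (iii) holds
because $g_jY$ lies in a compact set.
\end{proof}

\subsection{Entropy}

Let $H$ denote Shannon entropy. Tile $G^*$ by translates of a parallelogram, or
an interval, comparable to $B_t$. The tiles are the \emph{cells of level $t$}.
For a bounded random vector $Z$, let $H_t(Z)$ be the entropy of its cell of
level $t$. Let $H_*(Z)$ be defined in the same way with the dual Hodge ball of
$Y$. We write $[\tau]_t=\lfloor2^{-t}\tau\rfloor$.

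Changing $Z$ by a constant and by a random element of $KB_t$ changes $H_t(Z)$ by
$O(\log(2+K))$. For $t\le t'$ and any conditioning variable $\cA$, we have
\begin{gather}
-O(1)\le H_t(Z)-H_{t'}(Z)\le2(t'-t)+O(1),\notag\\
H_t(Z)-H_{t'}(Z)\ge H_t(Z\mid\cA)-H_{t'}(Z\mid\cA)-O(1).\label{concave}
\end{gather}
Indeed, up to $O(1)$ this difference is the conditional entropy of one cell
given the other. Adding an independent vector lowers $H_t$ by at most $O(1)$.
Finally, let $W,Z_1,\dots,Z_n$ be independent, with all $Z_i$ distributed as
$Z_1$. The Kaimanovich--Vershik inequality \cite{KV} (see \cite{Ho}), applied
after rounding to a lattice, gives
\begin{equation}\label{kv}
H_t(W+Z_1+\dots+Z_n)-H_t(W)\le n\big(H_t(W+Z_1)-H_t(W)\big)+O(n).
\end{equation}

\section{Separation of homology classes}\label{sepsec}

In this section $X$ is Diophantine with dense orbit, $s\in[0,1]$, and
$|\cdot|_t$ is the Hodge norm on $g_tu_sX$. A dyadic interval of length
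$4^{-t}$ is said to be of \emph{generation $t$}, and $I_t(s)$ is the one
containing $s$. Since $g_tu_s=u_{4^ts}g_t$, the norm $|\cdot|_t$ on $V$ varies by
a factor at most $2$ on such an interval.

\subsection{Growth of vectors chosen in advance}

The next lemma is proved in Appendix~\ref{appA}.

\begin{lemma}\label{growth}
Let $\cW$ be a non-trivial summand and $\vep,\rho>0$. There is
$c=c(\cW,\vep,\rho)>0$ with the following property. Suppose that, for each $k$
and each interval $I$ of generation at most $k$, a set $\cV(k,I)\subset\cW$ with
at most $2^{ck}$ elements is given. Then for almost every $s$ and all large $k$,
\[|v|_{t+n}\ge2^{(\Theta(\cW)-\vep)n}|v|_t\quad\text{whenever }t\le k,\
\rho k\le n\le k,\ v\in\cV(k,I_t(s)).\]
\end{lemma}

\begin{corollary}\label{generic}
Let $F\subset V^0$ be a plane. For almost every $s$, the pair $(u_sX,F)$ is
generic of type $\{2,3\}$.
\end{corollary}

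\begin{proof}
Since $g\ge3$, the bivector of $F$ has a non-zero primitive part. By
Lemma~\ref{growth} it grows at rate at least $\theta_2+\theta_3$. This rate is
the Birkhoff average of a bounded continuous function on the Grassmannian
bundle. Any limit of the empirical measures projects to $\mu$ and is carried by
sums of two Oseledets lines. So it must be $\mu_{\{2,3\}}$.
\end{proof}

\subsection{Rational planes close to the tautological plane}

A rational plane $\Delta\subset V$ transverse to $V^0$ is the graph of a map
$A_\Delta:\Vt\to V^0$. Let $\|A_\Delta\|_t$ be its operator norm at time $t$.
Let $q(\Delta)$ be the norm of the $\Lambda^2\Vt$-component of the primitive
integer bivector of $\Delta$. It does not depend on $s$ or $t$.

\begin{lemma}\label{planes}
There is $B=B(X)$ such that the following holds for every $\rho>0$, almost every
$s$ and all large $k$. With $Q=2^{\rho k}$, no $\Delta$ with $q(\Delta)\le Q$
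satisfies $\|A_\Delta\|_t\le Q^{-2B}$ at a time $t\le k$.
\end{lemma}

\begin{proof}
Suppose that $q(\Delta)\le Q$ and $\|A_\Delta\|_0\le1$. The symplectic complement
of $\Delta$ has rank $2g-2$ and, by Minkowski's theorem, is spanned by integer
vectors of norm $O(Q)$. One of them has non-zero holonomy, and this holonomy is
$O(Q\|A_\Delta\|_0)$. As $X$ is Diophantine, we can fix $B\ge7$ so that
$\|A_\Delta\|_0>Q^{-B}$ for all such $\Delta$, all $s$ and all large $Q$.

The norm of $A_\Delta$ changes by a factor at most $4$ in unit time. So if it
reaches $Q^{-2B}$, there is an earlier time $t$ at which it lies in
$[Q^{-B}/4,Q^{-B}]$. For large $k$ we also have $\lambda_t\ge1/Q$.

Fix an interval $I$ of generation $t$ on which $\lambda_t\ge1/Q$ somewhere. At
most one plane with $q(\Delta)\le Q$ has $\|A_\Delta\|_t\le Q^{-B}$ somewhere on
$I$. Indeed, the bivectors of two such planes have an exterior product of norm
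$O(Q^{2-B})$, while non-zero integer vectors of $\Lambda^2\Lambda^2V$ have norm
at least a constant times $\lambda_t^4$.

Let $e(s)\in\Vt$ be the vector, affine in $s$, with $|e(s)|_{t'}=2^{-t'}$ for
all $t'$. On $I$ we can write $2^te(s)=e_0+re_1$, where $r\in[0,1]$ parametrizes
$I$ and $e_0,e_1$ are orthonormal at time $t$ for the left endpoint. For every
$t'\ge t$,
\[\|A_\Delta\|_{t'}\ge2^{t'}|A_\Delta e(s)|_{t'}\ge
|A_\Delta e_0+rA_\Delta e_1|_t.\]
If $\|A_\Delta\|_t\ge Q^{-B}/4$ somewhere on $I$, the right side is at most
$Q^{-2B}$ only for a set of $r$ of measure $O(Q^{-B})$. Summing over $I$ and
$t\le k$ gives a set of $s$ of measure $O(kQ^{-B})$. We conclude by the
Borel--Cantelli lemma.
\end{proof}

\subsection{Exponential separation}

\begin{theorem}\label{separation}
Let $0\ne h\in V^0$ and $0<\delta<1$. There is $\beta>0$ such that, for almost
every $s$ and all large $k$,
\[v\in V_\Z,\quad0<|v|_k\le2^{\beta k}\quad\Longrightarrow\quad
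|\langle h,v\rangle|\ge2^{-\delta k}|h|_k.\]
\end{theorem}

\begin{proof}
Let $\eta>0$ be small in terms of $g$, $\theta_2$ and $B$. For $0\le i\le2g$ put
\[n_i=\lfloor\eta^i\delta k/(20g)\rfloor,\qquad\ell_i=\lfloor n_i/2\rfloor,
\qquad t_{2g}=k,\qquad t_i=t_{i+1}-\ell_i\quad(i<2g).\]
Thus $k-t_0\le n_0$. Let $|\cdot|'_i$ be the norm at time $t_i$ for the left
endpoint of $I_{t_i}(s)$, and let
\[\Delta_i=\operatorname{span}\big\{v\in V_\Z:\ |v|'_i\le2^{n_i},\
|\langle h,v\rangle|\le2^{-\delta k/2}|h|'_0\big\}.\]
Then $\Delta_i$ depends only on $k$ and $I_{t_i}(s)$. For large $k$ we have
$\Delta_{i+1}\subset\Delta_i$. It suffices to prove that $\Delta_{2g}=0$.

The space $\Delta_0$ has a basis of vectors as in its definition. Their exterior
product has norm at least $2^{-o(k)}$ at time $t_0$. By Cramer's rule, and since
$(2g+2)n_0\le\delta k/5$, we get
\begin{equation}\label{perp}
|\langle h,v\rangle|\le2^{-\delta k/4}|h|_t|v|_t\qquad
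(v\in\Delta_0,\ t_0\le t\le k).
\end{equation}
In particular $\Delta_0\ne V$. We show that $\Delta_{i+1}=\Delta_i\neq0$ is
impossible for large $k$, which will finish the proof.

Suppose that this happens. Let $\xi$ be the primitive integer multivector of
$\Delta_i$. Write $\xi=\xi'+\xi''$, where $\xi'$ lies in the trivial summands
and $\xi''$ in the others. By the definition of $\Delta_{i+1}$ we have
$|\xi|_{t_{i+1}}=O(2^{2gn_{i+1}})$. The norm of $\xi'$ is constant in time.
Lemma~\ref{growth} applies to the components of $\xi''$ from time $t_i$. Hence
\[|\xi'|=O(2^{2gn_{i+1}}),\qquad
|\xi''|_{t_i}=O(2^{2gn_{i+1}-\theta_2\ell_i/2}),\qquad
|\xi|_{t_i}\ge2^{-o(k)}.\]
For small $\eta$ this gives $|\xi''|_{t_i}\le2^{-\theta_2\ell_i/3}|\xi|_{t_i}$.

A decomposable multivector fixed by $\SL(\Vt)\times\operatorname{Sp}(V^0)$
represents an invariant subspace. By compactness of the Grassmannian,
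$\Delta_i$ is therefore close to $\Vt$ or to $V^0$ at time $t_i$. The second case
contradicts \eqref{perp}, because $h\in V^0$. In the first case $\Delta_i$ is a
plane with $q(\Delta_i)\le2^{3gn_{i+1}}$. The component of $\xi$ in
$\Vt\otimes V^0$ is a part of $\xi''$, so
$\|A_{\Delta_i}\|_{t_i}=O(2^{-\theta_2\ell_i/3})$. For small $\eta$ this
contradicts Lemma~\ref{planes}.
\end{proof}

\begin{definition}
A pair $(Y,G)$ is \emph{$\beta$-separated} if, for all large $t$, every
$v\in V_\Z$ with $0<|v|_t\le2^{\beta t}$ satisfies $\|\bar v\|_0\ge1$.
\end{definition}

\begin{corollary}\label{separated}
\textup{(i)} For every non-zero $G\subset V^0$ with $\dim G\le 2$ there is
$\beta>0$ such that $(u_sX,G)$ is $\beta$-separated for almost every $s$.

\textup{(ii)} For each $J$, $\mu_J$-almost every pair is $\beta$-separated for
some $\beta>0$.
\end{corollary}

\begin{proof}
Take $0\ne h\in G$. It grows at rate $\theta_2$ by Lemma~\ref{growth}. So (i)
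follows from Theorem~\ref{separation} with $\delta=\theta_2/2$.

For (ii), note that $\mu$-almost every $X$ has a dense orbit. It is also
Diophantine, by the Borel--Cantelli lemma, because the absolute periods are free
coordinates on $\cM$. The spaces $E_{\{2\}}$ and $E_{\{2,3\}}$ are determined by
growth in negative time, so they are constant along $s\mapsto u_sX$. For these
two types, (ii) follows from (i) and Fubini's theorem.

The line $E_{\{3\}}(u_sX)$ lies in the fixed plane $F=E_{\{2,3\}}(X)$, but it
depends on $s$. Apply Theorem~\ref{separation} to a vector of $F$ with
$\delta=\theta_3/4$. If $0<|v|_k\le2^{\beta k}$, the functional
$\langle\cdot,v\rangle$ on $F$ then has norm at least $2^{-\theta_3k/4}$ at time
$k$. Let $h_v\in F$ span its kernel.

Suppose that $v$ violates separation for $E_{\{3\}}$. The value of this
functional on a vector of $E_{\{3\}}$ of unit length at time $k$ is then at most
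$2^{-\theta_3k+o(k)}$. So at time $k$ the angle between $h_v$ and $E_{\{3\}}$ is
at most $2^{-\theta_3k/2}$. For $n=\lfloor\theta_3k/4\rfloor$ it follows that
$|h_v|_{k+n}\le2^{\theta_3n+o(k)}|h_v|_k$.

On the other hand, there are at most $2^{2g\beta k+o(k)}$ integer vectors with
$|v|_k\le2^{\beta k}$ somewhere on $I_k(s)$. If $\beta$ is small,
Lemma~\ref{growth} applies to all the corresponding $h_v$ at once, with
$\vep<\theta_2-\theta_3$. This is a contradiction for large $k$.
\end{proof}

\section{Entropy of paths}\label{entsec}

For a pair $(Y,G)$ let
\[e_m(Y,G)=\inf_SH_*(S(\tau)),\]
where $S$ ranges over the paths and $\tau$ is uniform on $[0,2^m)$. The function
$\liminf_me_m/m$ is invariant under $g_1$. It is therefore $\mu_J$-almost
everywhere equal to a constant $\alpha_J$. A path meets $O(2^m)$ cells of level
$0$, all within $O(1)B_m$. Using regular times we get
\begin{equation}\label{upper}
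\alpha_J\le\min(1,\Theta_J).
\end{equation}

\begin{definition}
The type $J$ has \emph{entropy growth} if for every $\kappa>0$ there is
$\delta_0(\kappa)>0$ such that the following holds for $\mu_J$-almost every pair
and all large $m$. For every path $S$, for $\tau$ uniform on $[0,2^m)$ and for
every bounded $Z$ independent of $\tau$,
\[H_*(Z)\ge\kappa m\quad\Longrightarrow\quad
H_*(S(\tau)+Z)\ge(\alpha_J+\delta_0)m.\]
\end{definition}

\subsection{From typical pairs to generic pairs}

The next proposition applies to every generic pair. It also replaces
independence by approximate independence.

\begin{proposition}\label{transfer}
Let $(Y,G)$ be generic of type $J$, let $\rho>0$, and let $k$ be large. Consider
$0\le t_1<t_2\le k$ with $L=t_2-t_1\ge\rho k$, and random variables $\cA$,
$\tau\in[0,2^{t_2})$ and $Z\in G^*$, where $\cA$ and $Z$ take finitely many
values. Let $S$ be a translate of a path, determined by $\cA$. Assume that,
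given $\cA$, the vector $Z$ lies in a translate of $kB_{t_2}$, and that
\begin{equation}\label{almost}
H([\tau]_{t_1}\mid Z,\cA)\ge(1-c)L.
\end{equation}
\begin{itemize}
\item[(i)] For every $\vep>0$ there is $c>0$ such that
$H_{t_1}(S(\tau)+Z\mid\cA)\ge(\alpha_J-\vep)L$.
\item[(ii)] Suppose that $J$ has entropy growth. For every $\kappa>0$ there are
$c,\delta>0$ such that $H_{t_1}(Z\mid\cA)\ge\kappa L$ implies
$H_{t_1}(S(\tau)+Z\mid\cA)\ge(\alpha_J+\delta)L$.
\end{itemize}
The constants $c$ and $\delta$ depend only on $J$, $\rho$ and $\vep$ or $\kappa$.
How large $k$ must be depends on these data and on the pair.
\end{proposition}

\begin{proof}
Write $\alpha=\alpha_J$ and fix a small $\eta>0$. Choose $K$ by
Lemma~\ref{regular} for the density $\eta\rho$. Then choose $m$ with
$\log K\le\eta m$, so large that a set of pairs of $\mu_J$-measure greater than
$1-\eta$ satisfies $e_m\ge(\alpha-\eta)m$. In case (ii) we require that these
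pairs also satisfy the implication defining entropy growth, for $\kappa/4$ and
this $m$. By Lemma~\ref{continuity} the same estimates hold, with errors $O(1)$,
on an open set $\cU$ of measure greater than $1-\eta$.

Call $i$ \emph{good} if it is $K$-regular and $(g_iY,G)\in\cU$. At a good time
the estimates hold for $H_i$ and for pieces of paths of duration $2^{i+m}$, with
errors $O(\eta m)$. For some residue class modulo $m$, all but a proportion
$O(\eta)$ of its elements in $[t_1,t_2]$ are good. We move $t_1$ up and $t_2$
down into this class, and add $[\tau]_{t_2}$ and the level $t_2$ cell of $Z$ to
$\cA$. This affects hypotheses and conclusions by $O(m+\log k)$, which we
ignore. Below, $i$ runs over this class in $[t_1,t_2)$.

Let $Z^i$ be the list of the cells of $Z$ at the levels $i,i+m,\dots,t_2$, and let
$\cA_i=(\cA,[\tau]_{i+m},Z^{i+m})$. Put $W=S(\tau)+Z$. Given $\cA_i$, the vector
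$W$ lies in a translate of $O(1)B_{i+m}$. So telescoping and \eqref{concave} give
\begin{equation}\label{local}
H_{t_1}(W\mid\cA)\ge\sum_i\big(H_i(W\mid\cA_i)-O(1)\big).
\end{equation}

On an atom of $\cA_i$, compare the law of $([\tau]_i,Z^i)$ with the product of
the uniform law on the $2^m$ values of $[\tau]_i$ and the law of $Z^i$. The mean
relative entropy is $m-H([\tau]_i\mid\cA_i,Z^i)$. By \eqref{almost} and the
chain rule, these quantities sum to at most $cL$. Take $c=\eta/m^3$. By Markov's
and Pinsker's inequalities, the two laws are within $O(1/m)$ in total variation,
except for a proportion $\eta$ of the pairs ($i$, atom). They live on $O(8^m)$
points. So on the remaining atoms $H_i(W)$ is within $O(1)$ of its value for the
product law. At good times that value is at least $(\alpha-O(\eta))m$. With
\eqref{local} this proves (i).

In case (ii), the chain rule and \eqref{almost} give
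\[\sum_iH(Z^i\mid\cA_i)\ge H(Z^{t_1}\mid\cA,[\tau]_{t_1})
\ge H_{t_1}(Z\mid\cA)-cL\ge(\kappa-c)L.\]
On each atom the entropy of $Z^i$ is at most $3m$. Hence it is at least
$\kappa m/2$ for a proportion at least $\kappa/12$ of the pairs ($i$, atom). For
all of these but a proportion $O(\eta)$ of the total, the bound improves to
$(\alpha+\delta_0(\kappa/4)-O(\eta))m$. For small $\eta$ we obtain (ii) with
$\delta=\kappa\delta_0(\kappa/4)/24$.
\end{proof}

\subsection{Entropy growth}

\begin{lemma}\label{lines}
Suppose that $\alpha_{\{2\}}=\theta_2$ and $\alpha_{\{3\}}=\theta_3$. Then for
$\mu_{\{2,3\}}$-almost every $(Y,G)$, every $\vep>0$ and all large $L$,
\[e_L(Y,\R h)\ge\log\big(|h|_L/|h|_0\big)-\vep L\qquad
\text{for all }0\ne h\in G.\]
\end{lemma}

\begin{proof}
Let $(Y,G)$ be generic, fix $\eta>0$, and take $K$ from Lemma~\ref{regular}. A
$K$-regular time for $G$ is $K$-regular for every line in $G$. Choose $m$ large
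with $\log K\le\eta m$. By the hypothesis, the Oseledets theorem and
Lemma~\ref{continuity}, there is an open set $\cU$ of pairs $(Y',\R h)$, of
measure greater than $1-\eta$ for both $\mu_{\{2\}}$ and $\mu_{\{3\}}$, on which
$e_m\ge\log(|h|_m/|h|_0)-3\eta m$.

Let $h_n\in G$ and $L_n\to\infty$. Consider the empirical measures of
$(g_iY,\R h_n)$, for $i\le L_n$ in a residue class modulo $m$. Any limit is
$g_m$-invariant, projects to $\mu$, and is carried by lines in $E_{\{2,3\}}$. It
is thus a convex combination of $\mu_{\{2\}}$ and $\mu_{\{3\}}$.

Consequently, for large $L$, all $h$ and a suitable residue class, all but a
proportion $O(\eta)$ of the times $i$ are $K$-regular with
$(g_iY,\R h)\in\cU$. As in \eqref{local}, the entropy of a path is at least the
sum of $\log(|h|_{i+m}/|h|_i)-O(\eta m)$ over these $i$, up to $O(\eta L)$. Each
omitted logarithm is at most $m$, and the lemma follows.
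\end{proof}

\begin{lemma}\label{inverse}
Suppose that $\alpha_J<\Theta_J$. If $J=\{2,3\}$, suppose also that
$\alpha_{\{2\}}=\theta_2$ and $\alpha_{\{3\}}=\theta_3$. Then $J$ has entropy
growth.
\end{lemma}

\begin{proof}
Write $\alpha=\alpha_J$, $\Theta=\Theta_J$ and $\gamma=\Theta-\alpha$. Fix
$\kappa>0$ and a typical pair $(Y,G)$. For this pair $H_0$ and $H_*$ differ by a
bounded amount. Let $L$ be large, let $\tau$ be uniform on $[0,2^L)$, and let $Z$
be independent of $\tau$ with $H_0(Z)\ge\kappa L-O(1)$. By the definition of
$\alpha$ we have $H_0(S(\tau))\ge(\alpha-o(1))L$.

Conditioning on $Z$ in \eqref{concave} gives
$H_0(S(\tau)+Z)\ge H_L(Z)+H_0(S(\tau))-O(1)$. We may therefore assume that
$H_L(Z)\le\kappa L/3$.

Fix $m_1$ large in terms of $\kappa$. Below, $i$ runs over the multiples of $m_1$
in $[0,L]$. Call $i$ \emph{branching} if
$H_i(Z)-H_{i+m_1}(Z)\ge\kappa m_1/4$. Each such difference is at most $3m_1$, so
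a proportion at least $\kappa/12$ of the $i$ are branching.

Let $Z',Z''$ be two copies of $Z$, conditionally independent given their common
cell of level $i+m_1$. If $i$ is branching, then
\begin{equation}\label{step}
1\le\|Z''-Z'\|_i\le C2^{m_1},\qquad\|Z''-Z'\|_{i+m_1}\le C
\end{equation}
with probability at least some $p=p(\kappa)>0$. Otherwise most of the
conditional laws would be almost concentrated on a translate of $B_i$, and would
have small entropy. Note that $Z$ has the law of $Z'+\epsilon(Z''-Z')$, where
$\epsilon\in\{0,1\}$ is an independent fair coin.

Now fix $\vep$ small compared with $\kappa\gamma$. Choose $K$ by
Lemma~\ref{regular} for the density $\vep/m_1$. Then choose a large multiple $m$
of $m_1$ with $m_1+\log K\le\vep m$. Call $i\le L-m$ \emph{good} if $i$ and $i+m$
are $K$-regular and $(g_iY,G)$ has the following properties:
\begin{itemize}
\item $e_m\ge(\alpha-\vep)m$;
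\item the volume on $G$ grows in time $m$ by at least $2^{(\Theta-\vep)m}$;
\item if $\dim G=2$, the inequality of Lemma~\ref{lines} holds for $\vep$ and
the length $m$.
\end{itemize}
By the ergodic theorem, all but a proportion $O(\vep)$ of the $i$ are good. Let
$W=S(\tau)+Z_1+\dots+Z_n$, with independent copies of $Z$, where $n$ is chosen
below. Conditioning on $[\tau]_{i+m}$ and on all the $Z_l$, we get for good $i$
\begin{equation}\label{plain}
H_i(W)-H_{i+m}(W)\ge(\alpha-O(\vep))m.
\end{equation}
We claim that if $i$ is also branching, then
\begin{equation}\label{better}
H_i(W)-H_{i+m}(W)\ge(\Theta-O(\vep))m.
\end{equation}

Write $Z_l=Z_l'+\epsilon_lb_l$ with $b_l=Z_l''-Z_l'$. Let $N$ be large in terms
of $m$ and $\vep$, and let $n$ be large in terms of $N$, $m_1$, $p$ and $\vep$. With
probability at least $1-\vep$, at least $pn/2$ of the $b_l$ satisfy \eqref{step}.
By the pigeonhole principle, $N$ of them then lie within $B_i/N$ of a single
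vector $b$ satisfying \eqref{step}. Condition on $[\tau]_{i+m}$, on all the
$Z'_l,Z''_l$, and on the coins of the other indices. Then $\sum Z_l$ is a constant
plus $\nu b$ plus an element of $B_i$, where $\nu$ is binomial with $N$ trials.

Put $R=\lceil1/\|b\|_{i+m}\rceil\le2^m$. For large $N$, all but a mass $\vep$ of
the law of $\nu$ is a mixture of uniform laws on $R$ consecutive integers.
Condition on this decomposition too. Up to a constant and an element of $B_i$,
the vector $W$ has become $S'+\nu'b$. Here $S'$ is a uniformly chosen point on a
piece of a path of duration $2^{i+m}$, and $\nu'$ is independent and uniform on
$\{0,\dots,R-1\}$. In particular $H_{i+m}(S'+\nu'b)=O(1)$. By \eqref{step},
\[H_i(\nu'b)\ge\log R-O(1)\ge\log\frac{\|b\|_i}{\|b\|_{i+m}}-O(\vep m).\]
If $\dim G=1$, the right side is at least $(\Theta-O(\vep))m$.

If $\dim G=2$, let $0\ne h\in G$ satisfy $b(h)=0$. The $h$-coordinate of
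$S'+\nu'b$ is that of $S'$. Conditioning first on this coordinate at scale
$N_i(h)$, and then on $S'$, we obtain
\[H_i(S'+\nu'b)\ge\log\frac{|h|_{i+m}}{|h|_i}
+\log\frac{\|b\|_i}{\|b\|_{i+m}}-O(\vep m).\]
The ratio $|h|_t/\|b\|_t$ is proportional to the area element of $G$ at time $t$,
up to a factor $O(K)$ at regular times. So the right side is again at least
$(\Theta-O(\vep))m$. By \eqref{concave}, this proves \eqref{better}.

The sum of $H_i(W)-H_{i+m}(W)$ over $i\le L-m$ is at most
$(m/m_1)(H_0(W)+O(1))$. So \eqref{plain} and \eqref{better} give
$H_0(W)\ge(\alpha+\gamma')L$, with $\gamma'=\kappa\gamma/20$. If
$H_0(S(\tau))\ge(\alpha+\gamma'/2)L$, we are done. Otherwise \eqref{kv} yields
\[H_0(S(\tau)+Z)\ge H_0(S(\tau))+\frac{\gamma'L}{2n}-O(1)
\ge\Big(\alpha+\frac{\gamma'}{3n}\Big)L.\]
The number $n$ depends only on $J$ and $\kappa$, as required.
\end{proof}

\subsection{The value of the entropy}

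\begin{lemma}\label{full}
If $J$ has entropy growth, then $\alpha_J=1$.
\end{lemma}

\begin{proof}
Suppose that $\alpha=\alpha_J<1$. By Corollary~\ref{separated}, we can take a
generic pair with $\liminf e_k/k=\alpha$ which is $\beta$-separated for some
$\beta<1/10$. Let $\vep>0$. For arbitrarily large $k$ there is a path with
\begin{equation}\label{small}
H_0(S(\tau))\le(\alpha+\vep)k,\qquad\tau\text{ uniform on }[0,2^k).
\end{equation}
For a suitable fixed $K$, there is a $K$-regular $j$ with
$\ell=k-j\in[\beta k/4,\beta k/2]$. Let $(v,a)$ and $y$ be the label and the height
at time $\tau$, as in Lemma~\ref{labels}. Up to a constant and a bounded error,
$S(\tau)=\Psi_a(y)+\bar v$.

There are $O(2^\ell)$ possible labels, and $\tau$ is determined by the label and
the height. Therefore
\[H(v,a)=\ell+O(1),\qquad H([y]_0\mid v,a)\ge j-O(1).\]
Let $\cA$ consist of $a$ and the level $j$ cell of $\bar v$. Then
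$H(\cA)=H_j(S(\tau))+O(1)$, and \eqref{concave} gives
\[H_0(S(\tau))\ge H(\cA)+H_0(\Psi_a(y)+\bar v\mid\cA)-O(1).\]
By Proposition~\ref{transfer}(i), the two terms on the right are at least
$(\alpha-\vep)\ell-O(1)$ and $(\alpha-\vep)j$.

If $H(\cA)\ge(1+\alpha)\ell/2$, this contradicts \eqref{small} for small $\vep$.
Otherwise we use separation. Two possible values of $v$ differ by a vector of
norm $O(2^\ell)\le2^{\beta j}$ at time $j$. So each cell of level $0$ contains
$O(1)$ of the points $\bar v$, and
\[H_0(\bar v\mid\cA)\ge\ell-H(\cA)-O(1)\ge(1-\alpha)\ell/2-O(1).\]
By Proposition~\ref{transfer}(ii), the second term is then at least
$(\alpha+\delta)j$, with $\delta>0$ independent of $\vep$. This again contradicts
\eqref{small} for small $\vep$.
\end{proof}

\begin{theorem}\label{entropy}
If $\theta_2+\theta_3>1$, then $\alpha_{\{2,3\}}=1$ and the type $\{2,3\}$ has
entropy growth.
\end{theorem}

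\begin{proof}
Let $j\in\{2,3\}$. If $\alpha_{\{j\}}<\theta_j$, then Lemmas~\ref{inverse}
and~\ref{full} give $\alpha_{\{j\}}=1$, which is absurd. So
$\alpha_{\{j\}}=\theta_j$ by \eqref{upper}. Since
$\alpha_{\{2,3\}}\le1<\Theta_{\{2,3\}}$, the same two lemmas now apply to
$\{2,3\}$.
\end{proof}

\section{Transience of $\Z^2$-covers}\label{transsec}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $F\subset V^0$ be the plane spanned by $f_1$ and $f_2$. The hypotheses are
invariant under rotations. So it suffices to treat the vertical flows $\phi^s$
of the surfaces $u_sX$, $s\in[0,1]$, viewed as flows on $X$. The maps $U$ of the
pairs $(u_sX,F)$ differ from each other, and from the position in the
$\Z^2$-cover, by bounded amounts. Fix one of them and fix $R>0$. Put
\[A_k=\big\{(s,z)\in[0,1]\times X:\ \|U(\phi^s_\tau z)-U(z)\|\le R
\text{ for some }\tau\in[2^k,2^{k+1}]\big\},\]
using any lift of $z$ and a fixed norm. We must show that almost every $(s,z)$
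lies in only finitely many $A_k$.

\vskip 2mm\emph{Choice of constants.} By Corollaries~\ref{generic}
and~\ref{separated}, there is $\beta<1/10$ such that $(u_sX,F)$ is generic of type
$\{2,3\}$ and $\beta$-separated for almost every $s$. By Theorem~\ref{entropy},
both parts of Proposition~\ref{transfer} apply, with $\alpha_J=1$. Take
$\rho=\beta/4$. Let $c_1,\delta$ be given by part (ii) for $\kappa=\beta/5$. Let
$c_2$ be given by part (i) for $\vep=c_1/8$. Take $K$ from Lemma~\ref{regular} for
the density $\beta/8$.

Let $D_k$ be the set of $s$ for which these two statements hold at $k$, the
separation inequality holds at all times $t\ge k/2$, and there is a $K$-regular
$j$ with $k-j\in[\beta k/4,\beta k/2]$. Let $j(s)$ be the least such $j$. Almost
every $s$ lies in $D_k$ for all large $k$. By the Borel--Cantelli lemma, it is
enough to prove that for some $c>0$ and all large $k$
\begin{equation}\label{goal}
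\operatorname{Leb}\{(s,z)\in A_k:s\in D_k\}\le2^{-ck}.
\end{equation}
We take $c$ small in terms of $\beta$, $\vep$ and $c_2$. Below, implied constants
may depend on $X$, $F$, $K$ and $R$.

\vskip 2mm\emph{A random return.} Suppose that \eqref{goal} fails for a large $k$.
Then there are $j$ and an interval $I$ of generation $j$ such that the event
\[\{s\in D_k,\ j(s)=j,\ (s,z)\in A_k\}\]
has relative measure at least $2^{-ck}/k$ in $I\times X$. Put $\ell=k-j$. Choose
$(s,z,\tau)$ uniformly in $I\times X\times[0,2^k)$, and condition on
$(s,\phi^s_\tau z)$ lying in this event. The flows preserve area, so the
resulting law has density at most $k2^{ck}$. Put $\varpi=(s,z)$. Choose
measurably $\tau'\in[\tau+2^k,\tau+2^{k+1}]$ with
$\|U(\phi^s_{\tau'}z)-U(\phi^s_\tau z)\|\le R$.

Fix one $s_0\in I\cap D_k$ with $j(s_0)=j$. From now on cells, labels and heights
refer to the pair $(u_{s_0}X,F)$. On $g_ju_{s_0}X$, the flow $\phi^s$ has direction
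$(-r,1)$, where $r=4^j(s-s_0)\in[-1,1]$. Fix a lift of $z$. Let $\Lambda=(v,a)$ and
$y$ be the label and height of $\phi^s_\tau z$, and let $\Lambda'=(v',a')$ and $y'$
be those of $\phi^s_{\tau'}z$. Put $w=v-v'$ and $\cA=(a,a')$. By
Lemma~\ref{labels}(i),
\begin{equation}\label{return}
\Psi_a(y)+\bar w=\Psi_{a'}(y')+O(1).
\end{equation}
Given $\cA$, the vector $\bar w$ thus lies in a translate of $O(1)B_j$. Also,
$\Psi_{a'}$ meets $O(2^j)$ cells of level $0$. Hence
\begin{equation}\label{toosmall}
H_0(\Psi_a(y)+\bar w\mid\cA)\le j+O(1).
\end{equation}
We will contradict this by checking the hypotheses of
Proposition~\ref{transfer}(ii) on $[0,j]$.

\vskip 2mm\emph{The class $w$ has large entropy.} By Lemma~\ref{labels}(iii), the
holonomy of $w$ on $g_ju_{s_0}X$ is $\pm t(-r,1)+O(1)$ for some
$t\in[2^\ell,2^{\ell+1}]$. So $w$ determines $r$ up to $O(2^{-\ell})$. By the bound
on the density, each value of $w$ has probability $O(k2^{ck-\ell})$. Moreover
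$|w|_j=O(2^\ell)$. By separation for $s_0$, each cell of level $0$ contains $O(1)$
of the possible points $\bar w$. Therefore
\begin{equation}\label{noise}
H_0(\bar w\mid\cA)\ge\ell-ck-O(\log k)\ge\kappa j.
\end{equation}

\vskip 2mm\emph{The height $y$ is almost independent of $w$.} Given $\varpi$, each
of $\Lambda$ and $\Lambda'$ takes $O(2^\ell)$ values. The time $\tau$ is determined
by $\varpi$, $\Lambda$ and $y$. Since $H([\tau]_0\mid\varpi)\ge k-ck-\log k$, we get
\begin{equation}\label{height}
H([y]_0\mid\varpi,\Lambda)\ge j-ck-O(\log k).
\end{equation}
In the same way, the entropy of $[\tau]_j$ given the value of $\varpi$ falls short
of $\ell$ by at most $ck+\log k$ on average. For small $c$, it is at least
$(1-c_2)\ell$ with probability at least $1-\vep$.

For these values of $\varpi$, apply Proposition~\ref{transfer}(i) to $(u_sX,F)$ on
$[j,k]$, with $Z=0$. The time $j$ is $K$-regular for both $s$ and $s_0$, and they
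lie in the same interval of generation $j$. So the two balls $B_j$ are comparable.
If $\Gamma$ denotes the level $j$ cell of $U(\phi^s_\tau z)$, we obtain
\[H(\Gamma\mid\varpi)\ge(1-2\vep)\ell-O(1).\]
Each of $\Lambda$ and $\Lambda'$ determines $\Gamma$ up to $O(1)$ choices; for
$\Lambda'$ this is because $\tau'$ is a return time. Hence
\[H(\Lambda'\mid\varpi,\Lambda)\le H(\Lambda'\mid\varpi)-H(\Gamma\mid\varpi)+O(1)
\le2\vep\ell+O(1).\]
Together with \eqref{height}, this gives
\begin{equation}\label{indep}
H([y]_0\mid\bar w,\cA)\ge H([y]_0\mid\varpi,\Lambda,\Lambda')
\ge j-3\vep k\ge(1-c_1)j.
\end{equation}

\vskip 2mm By \eqref{noise}, \eqref{indep} and Proposition~\ref{transfer}(ii) for
$s_0$, the left side of \eqref{toosmall} is at least $(1+\delta)j$. This is a
contradiction for large $k$, and \eqref{goal} follows.
\end{proof}

\begin{remark}\label{sharp}
If $\theta_2+\theta_3<1$, the cover is recurrent in almost every direction. This
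is the usual counting argument behind the criterion of \cite{CF}, with a box in
place of a ball. By Corollary~\ref{generic}, at regular times $k$ the set $B_k$
has area $2^{(\theta_2+\theta_3+o(1))k}$. So an orbit of length $2^k$ visits
$o(2^k)$ sites of $\Z^2$. The range of a transient stationary walk, however,
grows linearly, by the Kesten--Spitzer--Whitman theorem. We do not treat the
case $\theta_2+\theta_3=1$.
\end{remark}

\section{The billiard with parallelogram obstacles}\label{billsec}

\subsection{The unfolding}

Let $p\in\mathcal P$. Let $\Pi$ be the torus $\C/(\Z L_1+\Z L_2)$ with the interior
of the parallelogram, centred at $0$, removed. The reflections in the sides
generate the dihedral group $D$ of order $6$. Gluing six copies of $\Pi$ gives a
translation surface $(X(p),\omega(p))$, whose directional flows are the billiard
flows on $\Pi$.

The table has two corners of angle $5\pi/3$ and two of angle $4\pi/3$. At each
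corner the two reflections generate $D$, so each corner gives a single singular
point, of angle $10\pi$ or $8\pi$. Thus $X(p)\in\mathcal H(4,4,3,3)$ and $g=8$.

The map $z\mapsto-z$, applied in every copy of $\Pi$, defines an involution
$\iota$ with derivative $-1$. Since the obstacles are disjoint, the three non-zero
points of order two lie in the interior of $\Pi$. So $\iota$ has $18=2g+2$ fixed
points and is hyperelliptic. It exchanges opposite corners. Hence $X(p)$ lies in
the hyperelliptic locus $\cM$ of double covers of the connected genus zero
stratum $\mathcal Q(8,6,-1^{18})$.

\begin{lemma}\label{exponents}
The exponents of $\cM$ satisfy $\theta_2+\theta_3>1$.
\end{lemma}

\begin{proof}
For the locus over a genus zero stratum $\mathcal Q(d_1,\dots,d_n)$, the sum of
the positive exponents is $\frac14\sum_{d_i\text{ odd}}1/(d_i+2)$
\cite[Corollary~1]{EKZ}. Here this is $18/4$, so
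$\theta_2+\dots+\theta_8=7/2$. These seven numbers have mean $1/2$, and they are
distinct by (A).
\end{proof}

The planar billiard is the $\Z^2$-cover of $X(p)$ defined by the pull-backs
$f_1,f_2$ of a basis of the integer cohomology of the torus. They are independent,
because a single copy of $\Pi$ carries the homology of the torus. Let $\varrho$ be
the automorphism of $X(p)$ given by a rotation in $D$, with
$\varrho^*\omega=\zeta\omega$ and $\zeta=e^{2\pi i/3}$. It fixes $f_1$ and $f_2$, so
$\int f_i\wedge\omega=0$. There is therefore no drift in any direction.

\subsection{Typical parameters}

We work locally in $p$ and identify the cohomology groups of the surfaces $X(p)$.
Cut $\Pi$ into polygons along segments joining corners. Each edge vector is an
integer combination of $a$, $be^{i\pi/3}$, $L_1$ and $L_2$. So the periods of
$\omega(p)$ are $\R$-linear in $p\in\R^6$, with coefficients in
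$\Z[\zeta]\cup i\Z[\zeta]$.

\begin{lemma}\label{span}
The real and imaginary parts of the classes $[\omega(p)]\in H^1(X,\C)$ span a
subspace of $V$ of dimension $12$.
\end{lemma}

\begin{proof}
The linear map $p\mapsto[\omega(p)]$ is injective. Indeed, $L_1$ and $L_2$ are
periods of loops in one copy of $\Pi$. A side of length $a$ has three preimages in
$X$, which join the same two singular points and are permuted by $\varrho$. The
difference of two of them is a loop whose period is a fixed non-zero multiple of
$a$. The same holds for $b$.

The reflection $\sigma\in D$ in the real axis satisfies
$\sigma^*\omega=\bar\omega$. So the image of our map is fixed by the antilinear
involution $c\mapsto\overline{\sigma^*c}$, and its complex span has dimension $6$.
This span lies in the $\zeta$-eigenspace of $\varrho^*$, so it meets its conjugate
trivially.
\end{proof}

The next argument, which deduces a large orbit closure from the deformations of
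a polygon, follows Mirzakhani and Wright \cite{MW}.

\begin{proposition}\label{typical}
For almost every $p\in\mathcal P$, the surface $X(p)$ is Diophantine and, after
normalizing its area, its orbit is dense in $\cM$.
\end{proposition}

\begin{proof}
Let $u\in H_1(X,\Z)\cong\Z^{16}$. The linear form $p\mapsto\int_u\omega(p)$ is either
zero or has a coefficient of modulus at least $1$. By Lemma~\ref{span}, the $u$
for which it is zero form a group of rank $4$. For the other $u$, the
Borel--Cantelli lemma shows that almost every $p$ satisfies
$|\int_u\omega(p)|\ge C(p)^{-1}|u|^{-17}$. So $X(p)$ is Diophantine.

Orbit closures are locally finite unions of real linear subspaces in period
coordinates, and there are countably many of them \cite{EMM}. Suppose that
$\mathcal N\subset\cM$ is the orbit closure of $X(p)$ for a set of $p$ of positive
measure. Then one of these subspaces contains the periods of $\omega(p)$ for an
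open set of $p$. By Lemma~\ref{span}, the rank of $\mathcal N$, that is, half the
dimension of its tangent space in absolute cohomology, is at least $6$.

By the theorem of Apisa and Wright \cite{AW}, an orbit closure of rank at least
$g/2+1=5$ is either a component of a stratum or the locus of all holonomy double
covers of a component of a stratum of quadratic differentials. The first case is
excluded, since $\cM$ has codimension one in its stratum.

In the second case let $\iota'$ be the holonomy involution. It commutes with the
hyperelliptic involution $\iota$. If $\iota'\ne\iota$, then $\iota\iota'$ is a
translation involution, and the tangent space of $\mathcal N$ in absolute
cohomology is pulled back from $X/\iota\iota'$. This quotient has genus at most
$4$ by the Riemann--Hurwitz formula, which contradicts the bound on the rank. So
$\iota'=\iota$ and $\mathcal N=\cM$.
\end{proof}

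\begin{proof}[Proof of Theorem~\ref{billiard}]
By Lemma~\ref{exponents} and Proposition~\ref{typical}, Theorem~\ref{main} applies
to $X(p)$, $f_1$ and $f_2$ for almost every $p$. The projection from the
$\Z^2$-cover to the planar table is proper, and it maps straight trajectories to
billiard trajectories.
\end{proof}

\begin{remark}
For rectangles the unfolding group contains $-1$. The classes $f_1,f_2$ then lie
in a rational invariant subbundle which is orthogonal to the tangent space of the
orbit closure. Cylinders on which this subbundle vanishes persist under
renormalization, and they produce the recurrence in \cite{AH}.
Theorem~\ref{separation} says that nothing of this kind happens for our
parallelograms. We have not determined the orbit closures for other angles
$m\pi/n$ with $n$ odd, and we make no claim about them.
\end{remark}

\appendix

\section{Growth of vectors: proof}\label{appA}

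\begin{proof}[Proof of Lemma~\ref{growth}]
Write $\Theta=\Theta(\cW)$. We first show that, for $\mu$-almost every $Y$,
\begin{equation}\label{uniform}
\lim_{m\to\infty}\ \sup_{v\in\cW,\ |v|_Y=1}\ \int_{-1}^1
\Big(\Theta-\frac1m\log|v|_{g_mu_rY}\Big)^+dr=0.
\end{equation}
Let the orbit of $Y$ be dense, and let $v_m$ be any unit vectors. Average the
points $(g_tu_rY,\R v_m)$ over real $t\in[0,m]$ and $r\in[-1,1]$. By (B), any limit
of these measures projects to $\mu$. It is invariant under all $g_t$ and $u_s$, so
by (D) it is carried by the top Oseledets space. The logarithmic growth in unit
time is a bounded continuous function on the projective bundle. Hence the mean
over $r$ of $m^{-1}\log|v_m|_{g_mu_rY}$ tends to $\Theta$. For almost every $Y$ and
$r$, the operator norm along $g_tu_rY$ grows at rate $\Theta$. Bounded convergence
now gives \eqref{uniform}.

Fix a small $\eta>0$. For large $m$, the set $\cU$ of surfaces for which the
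supremum in \eqref{uniform} is less than $\eta$ is open and has measure greater
than $1-\eta$.

Fix $t$, $n$, an interval $I$ of generation $t$ and $0\ne v\in\cW$. Let $s$ be
uniform in $I$, and let $\mathcal F_i$ be generated by the intervals of generation
$i$. For $i=t,t+m,t+2m,\dots$ put
\[\xi_i=\log|v|'_{i+m}-\log|v|'_i,\]
where $|\cdot|'_i$ is the norm at time $i$ for the left endpoint of $I_i(s)$. Then
$\xi_i$ is $\mathcal F_{i+m}$-measurable and $|\xi_i|=O(m)$. If $g_iu_{s'}X\in\cU$ for
some $s'\in I_i(s)$, then
\[\mathbb E(\xi_i\mid\mathcal F_i)\ge(\Theta-\eta)m-O(1).\]
By Azuma's inequality,
\[\sum_{i\le t+n-m}\big(\xi_i-\mathbb E(\xi_i\mid\mathcal F_i)\big)\ge-\eta n\]
outside a subset of $I$ of relative measure at most $2^{-c'n}$, where
$c'=c'(\eta,m)>0$.

Take $c=c'\rho/2$. We can then sum over $t$, $n$, $I$ and $v\in\cV(k,I)$, and apply
the Borel--Cantelli lemma. By (B), for almost every $s$ and large $k$, we have
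$g_iu_sX\in\cU$ for all but a proportion $2\eta$ of the times $i$ in the sum. Hence
\[\log(|v|_{t+n}/|v|_t)\ge(\Theta-O(\eta))n-O(n/m)-O(m).\]
This proves the lemma, for $\eta$ small and $m$ large.
\end{proof}

\section{Regular times: proof}\label{appB}

\begin{proof}[Proof of Lemma~\ref{regular}]
Let $\mathcal K\subset\cM$ be compact. If $g_tY\in\mathcal K$, then $U^t(h)$ varies
by $O(|h|_t)$ along any path of length at most $1$ on $g_tY$. Suppose that also
$g_{t+n}Y\in\mathcal K$. Any two points are joined by a path of length $O(1)$ on
$g_tY$, and this path has length $O(2^n)$ on $g_{t+n}Y$. Therefore
\begin{equation}\label{oscil}
\osc\,(U^{t+n}-U^t)(h)=O(4^n|h|_t).
\end{equation}

Let $\eta>0$ be small compared with $\vep$ and $\theta_3$. By the Oseledets theorem
there are $m$ and a relatively compact open set $\cU$ of pairs, with
$\mu_J(\cU)>1-\eta^2$, on which $|h|_m\ge2^{\theta_3m/2}|h|_0$ for all $h\in G$. Let
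$\mathcal K$ contain the projection of $\cU$.

For a generic pair, call $n$ \emph{bad} if $(g_{nm}Y,G)\notin\cU$. The bad integers
have upper density at most $\eta^2$. By the one-sided maximal inequality, all $n$
outside a set of upper density at most $\eta$ have the following property: for
every $r\le n$, the interval $[n-r,n]$ contains at most $\eta(r+1)$ bad integers.

Fix such an $n$ and put $t=nm$. Then $n$ itself is not bad. At a bad step the norm
drops by a factor at most $2^m$, so
\[|h|_{t-rm}=O(2^{-\theta_3rm/4}|h|_t)\qquad(h\in G,\ r\le n).\]
If $n-r$ is not bad and $r\ge1$, the next integer which is not bad is at distance
at most $\eta r+2$. We sum \eqref{oscil} over consecutive integers which are not
bad. For small $\eta$ the sum is dominated by a geometric series. The term
preceding the first such integer is $O(|h|_0)$, with a constant depending on the
pair, and it is at most $|h|_t$ for large $t$. Thus
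\[\osc\,(U^t-U)(h)=O(|h|_t),\]
with a constant independent of the pair.

A vertical segment of duration $2^t$ on $Y$ has length $1$ on $g_tY$. So $U^t(h)$,
and hence $U(h)$, varies by $O(|h|_t)$ along it. It follows that
$N_t(h)=O(|h|_t)$. After increasing the constants, the same estimates hold at all
times in $[t,t+m)$. All these times are therefore $K$-regular, with $K$ depending
only on $J$ and $\eta$.
\end{proof}

\end{document}
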